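\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{oss}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Singular solutions of the critical $p$-Laplace equation]{A classification result for singular solutions of the critical $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $1<p<n$, positive solutions of the critical $p$-Laplace equation with an isolated singularity are shown to be radial in $\R^n\setminus\{0\}$, and asymptotic to a Fowler solution in a punctured ball.
\end{abstract}

\maketitle

\section{Introduction}
\noindent This paper studies isolated singularities of the critical equation
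\begin{equation}\label{E}
-\Delta_p u=u^q,\qquad u>0,\qquad q=\frac{np}{n-p}-1,
\end{equation}
where $\Delta_p u=\dv(|\nabla u|^{p-2}\nabla u)$ and $1<p<n$. By a solution in an open set of $\R^n$ we mean a positive $C^1$ function which satisfies \eqref{E} in the sense of distributions. No growth or energy condition is imposed, either at the singular point or at infinity.

\medskip\noindent Set
$$a=\frac{n-p}{p},\qquad \gamma=\frac{n-p}{p-1},\qquad p'=\frac p{p-1}.$$
Equation \eqref{E} is invariant under translations and under the scaling $u_r(x)=r^au(rx)$. It has two known families of global solutions. The first consists of the bubbles
\begin{equation}\label{bubble}
U_{\lambda,x_0}(x)=\left(\frac{n^{1/p}\gamma^{1/p'}\lambda^{1/(p-1)}}{\lambda^{p'}+|x-x_0|^{p'}}\right)^{a},\qquad \lambda>0,\ x_0\in\R^n.
\end{equation}
The second consists of the \emph{Fowler solutions}, that is, the radial solutions in $\R^n\setminus\{0\}$ for which $|x|^au$ lies between two positive constants. The simplest is $a^a|x|^{-a}$; for the others $|x|^au$ is a periodic function of $\log|x|$. We prove that there is nothing else:

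\begin{thm}\label{thm1}
Let $u$ be a solution of \eqref{E} in $\R^n\setminus\{0\}$. Then $u$ is either a bubble or a Fowler solution.
\end{thm}

\begin{thm}\label{thm2}
Let $u$ be a solution of \eqref{E} in $B_1(0)\setminus\{0\}$. Then either $u$ extends to a solution in $B_1(0)$, or there is a Fowler solution $u_F$ such that, for every $\delta\in(0,1)$,
$$u(x)=u_F(x)\big(1+O(|x|^\delta)\big)\qquad\hbox{as }x\to0.$$
\end{thm}

\noindent For $p=2$ these results are due to Caffarelli, Gidas and Spruck \cite{CGS}, with the refined asymptotics of Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS}. Both papers rely on the Kelvin transform and on the method of moving planes.

\medskip\noindent For $p\neq2$ the equation has no Kelvin invariance. Radial solutions, and singularities for smaller exponents, were analyzed in \cite{BV,GuVe,Ser1,Ser2}. Serrin and Zou \cite{SeZo} obtained sharp bounds near a singularity for subcritical exponents, and symmetry of singular solutions of Dirichlet problems in bounded domains was studied in \cite{EMS}. At the critical exponent, progress has concerned entire solutions. Those with finite energy are bubbles \cite{DMMS,Sci,Vet}, see also \cite{CFR}. The energy assumption was removed in \cite{CMR,Ou} for certain ranges of $p$. The recent preprint \cite{Le} gives a classification without finite energy, also for anisotropic operators, together with a Harnack inequality of Schoen type.

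These methods do not reach singular solutions. The decay $|x|^{-a}$ is too slow to start the moving planes, and the integral identities of \cite{CFR,CMR,Ou,SeZo} force the vanishing of a tensor which is not zero on Fowler solutions. To our knowledge, for $p\ne2$ both the symmetry and the bound $u\le C|x|^{-a}$ have remained open.

\medskip\noindent We start from the way Esposito \cite{Esp} avoided moving planes for the $n$-Liouville equation. One applies a sharp isoperimetric inequality on each level set, and a Pohozaev identity then shows that no loss can have occurred. This scheme has its roots in \cite{ChKi,KePa,Lio}, see also \cite{Serra}. It does not apply directly to \eqref{E}, since the isoperimetric deficit now appears with a weight that changes sign (Remark \ref{rem}). We therefore replace the classical inequality with one attached to the torsion function $\psi_t$ of $\Omega_t=\{u>t\}$. In Section 3 we show, after a regularization, that
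\begin{equation}\label{mono}
t\mapsto\int_{\partial\Omega_t}|\nabla u|^p\,\big(|\nabla\psi_t|-\langle x,\nu\rangle\big)
\end{equation}
is monotone, and is constant only if the level sets are spheres. The second term in \eqref{mono} is the Pohozaev boundary term. The sign comes from the subharmonicity of the square root of Weinberger's function \cite{Wei}. Torsion functions of level sets were used for a different symmetry problem in \cite{GPSY}, and the formula plays a role similar to that of Brock's continuous symmetrization \cite{Bro}.

\medskip\noindent Since $q$ is critical, \eqref{mono} is scale invariant. It is thus bounded whenever $u$ is comparable to $|x|^{-a}$, which forces radial symmetry first at both ends and then everywhere. In Section 4 we show that every non-removable singularity is comparable to $|x|^{-a}$, by a Pohozaev analysis of necks in the style of Schoen (see \cite{KMPS,LiZhu} for $p=2$). This needs a Harnack inequality of the kind found in \cite{Le}. We claim no novelty for it, but prove it in Section 2 to keep the paper self-contained. Theorem \ref{thm2} is completed in Section 5.

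\section{Some estimates}
\noindent We write $B_r=B_r(0)$, $\omega_n=|B_1|$, and often use
$$q+1-p=\frac pa,\qquad aq=n-a,\qquad (\gamma-a)(p-1)=a,\qquad \gamma q>n.$$
We first recall some standard facts.

\medskip\noindent If $u$ solves \eqref{E} in $B_\ell(x)$ and $u\le\Lambda\ell^{-a}$ there, then by \cite{Dib,Ser1,Tol}
\begin{equation}\label{har}
C^{-1}u(x)\le u\le Cu(x),\qquad \ell|\nabla u|+\ell^{1+\alpha}[\nabla u]_{\alpha}\le Cu(x)\qquad\hbox{in }B_{\ell/2}(x),
\end{equation}
with $\alpha\in(0,1)$ and $C=C(n,p,\Lambda)$. Moreover, $u$ is smooth where $\nabla u\neq0$.

\medskip\noindent A solution in $B_{2r}\setminus\{0\}$ extends to a $p$-superharmonic function in $B_{2r}$, and $\mu=-\Delta_pu$ is a Radon measure with $\mu\ge u^qdx$. Setting $m(r)=\inf_{B_r}u=\min_{\partial B_r}u$, one has \cite{HKM,KiMa}
\begin{equation}\label{sup}
r^{-n}\int_{B_r}u^{p-1}+r^{p-n}\mu(B_r)\le C\,m(r)^{p-1}.
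\end{equation}
In particular,
\begin{equation}\label{mr}
m(r)\le Cr^{-a},\qquad m(r/2)\le Cm(r).
\end{equation}

\noindent By the Pohozaev identity for $C^1$ solutions \cite{DMS}, if $u$ solves \eqref{E} in a punctured ball around $y$, then
$$\Po(u;y)=\int_{\partial B_r(y)}\Big[|\nabla u|^{p-2}\partial_\nu u\,(au+r\partial_\nu u)-\frac rp|\nabla u|^p+\frac{r}{q+1}u^{q+1}\Big]$$
does not depend on $r$, and it vanishes if $u$ is a solution across $y$. The number $\Po(u)=\Po(u;0)$ is scale invariant. For $p$-harmonic functions the same holds with the last term omitted, and we then write $\Po_0$. A computation gives
\begin{equation}\label{P0}
\Po_0(A+b|x|^{-\gamma})=-a\,n\omega_n(b\gamma)^{p-1}A.
\end{equation}
If $W>0$ is $p$-harmonic in a punctured neighborhood of $0$, then by \cite{KiVe,Ser1} there is $b\ge0$ such that
\begin{equation}\label{KV}
W-b|x|^{-\gamma}\hbox{ is bounded near }0,\qquad -\int_{\partial B_r}|\nabla W|^{p-2}\partial_\nu W=n\omega_n(b\gamma)^{p-1}.
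\end{equation}
If $b>0$, then also $|x|^{\gamma+k}D^k(W-b|x|^{-\gamma})\to0$ as $x\to0$, for all $k\ge1$.

\medskip\noindent Finally, let $u$ be a Fowler solution. Since $\mu(B_r)$ is comparable to $r^a$, the function $-u'$ is comparable to $r^{-a-1}$. In the variables $s=\log r$, $y=r^au$, $\zeta=(-r^{a+1}u')^{p-1}$, the equation becomes
\begin{equation}\label{ham}
\dot y=-\mathcal H_\zeta,\qquad \dot\zeta=\mathcal H_y,\qquad \mathcal H=\frac{\zeta^{p'}}{p'}+\frac{y^{q+1}}{q+1}-ay\zeta,
\end{equation}
and $\Po(u)=n\omega_n\mathcal H$. In the quadrant $y,\zeta>0$ the only critical point of $\mathcal H$ is a nondegenerate minimum, with $y=a^a$ and $\mathcal H<0$. Any other orbit which stays in a compact subset of the quadrant is closed. At its two turning points $\mathcal H=\frac{y^{q+1}}{q+1}-\frac{(ay)^p}{p}$, and this function of $y>0$ takes only negative values twice, and none more than twice. Hence Fowler solutions satisfy $\Po(u)<0$, and $\Po(u)$ determines the orbit.

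\begin{lm}\label{core}
Let $u$ solve \eqref{E} near $\overline{B_\ell(z)}$, with $u(z)\ge\ell^{-a}$. Then $\int_{B_\ell(z)}u^q\ge c/\sup_{B_\ell(z)}u$, where $c=c(n,p)>0$.
\end{lm}
\begin{proof}
Let $z'$ maximize $u(x)(\ell-|x-z|)^a$ on $\overline{B_\ell(z)}$, and set $h=u(z')$, $\varrho=h^{-1/a}/2$. The maximum is at least $1$, so $2\varrho\le\ell-|z'-z|$ and $u\le2^ah$ in $B_\varrho(z')$. By \eqref{har}, $\int_{B_{\varrho/2}(z')}u^q\ge ch^{q-n/a}=c/h$.
\end{proof}

\noindent The next result describes a solution at the scales where it is small.
\begin{pro}\label{comp}
Let $u_k$ solve \eqref{E} in $B_{R_k}\setminus\{0\}$, with $R_k\to\infty$ and $m_k=\inf_{B_1}u_k\to0$. Assume that $m_k^{p-1}u_k$ is locally uniformly bounded in $\R^n\setminus\{0\}$. Then, along a subsequence, $W_k=u_k/m_k\to W$, where either
\begin{itemize}
\item[(i)] $W=A+b|x|^{-\gamma}$ with $A,b\ge0$, and the convergence is in $C^1_{\rm loc}(\R^n\setminus\{0\})$, or
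\item[(ii)] $W=b|x-y|^{-\gamma}$ with $b>0$, $y\ne0$, and the convergence is in $C^1_{\rm loc}(\R^n\setminus\{0,y\})$.
\end{itemize}
Moreover, $\inf_{B_r}W_k\to\inf_{B_r}W$ for all $r>0$, and $\Po(u_k)\to0$. If $\Po(u_k)=0$ for all $k$, then $Ab=0$ in {\rm(i)}.
\end{pro}
\begin{proof}
By \eqref{sup} the measures $-\Delta_pW_k\ge m_k^{1-p}u_k^q\,dx$ are locally bounded, so we may assume that they converge weakly to a measure $\mu$. Let $\Sigma$ be the set of points $y\ne0$ such that the sequence $u_k$ is unbounded in every neighborhood of $y$. Lemma \ref{core} and the bound on $m_k^{p-1}u_k$ give $\mu(\{y\})\ge c$ for $y\in\Sigma$, with $c>0$ locally uniform in $\R^n\setminus\{0\}$. So $\Sigma$ is locally finite there, and $O=\R^n\setminus(\Sigma\cup\{0\})$ is open and connected.

By \eqref{har}--\eqref{mr}, a subsequence of $W_k$ converges in $C^1_{\rm loc}(O)$ to some $W>0$. Since $-\Delta_pW_k=m_k^{p/a}W_k^q$, the limit is $p$-harmonic. Also, $m_k^{-p}\Po(u_k;y)\to\Po_0(W;y)$ at every isolated point $y$ of $\Sigma\cup\{0\}$.

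\medskip\noindent Suppose that $\Sigma=\emptyset$, and let $A=\inf W$. As $\min_{\partial B_r}W$ decreases to $A$, the Harnack inequality gives $W\to A$ at infinity. Then \eqref{KV} and the comparison principle yield (i).

\medskip\noindent Suppose instead that $y\in\Sigma$, and write $r=|x-y|$. Since $\mu(\{y\})>0$, \eqref{KV} holds at $y$ with $b>0$. Compare $W_k$ with multiples of $r^{-\gamma}-R^{-\gamma}$ in $B_R(y)\setminus B_\epsilon(y)$, and let $k\to\infty$, $\epsilon\to0$, $R\to\infty$. This gives
$$h:=W-br^{-\gamma}\ge0\qquad\hbox{in }O.$$
Near $y$, the bounded function $h$ solves a linear equation which, after rescaling, is uniformly elliptic with smooth coefficients on dyadic annuli. If $\bar h(r)$ is its spherical mean, the Harnack and Schauder estimates give $h+r|\nabla h|\le C\bar h(r)$.

Expanding the flux in \eqref{KV} around $br^{-\gamma}$, we find $r\bar h'=O(r^\gamma\bar h^2)$. Expanding $\Po_0$ in the same way, we get
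$$\Po_0(W;y)=-a\,n\omega_n(b\gamma)^{p-1}\bar h+O(r|\bar h'|+r^\gamma\bar h^2)=-\big[a\,n\omega_n(b\gamma)^{p-1}+o(1)\big]\bar h(r)$$
as $r\to0$. But $\Po(u_k;y)=0$, so $\Po_0(W;y)=0$ and $h=0$ near $y$. The gradient of $r^{-\gamma}$ never vanishes, so the strong comparison principle gives $h\equiv0$ in $O$. Thus $\Sigma=\{y\}$ and (ii) holds.

\medskip\noindent The infima converge because they are attained on spheres and are monotone in $r$. The assertions on $\Po(u_k)$ follow from $m_k^{-p}\Po(u_k)\to\Po_0(W)$ and \eqref{P0}.
\end{proof}

\noindent We can now prove the Harnack inequality.
\begin{thm}\label{schoen}
If $u$ solves \eqref{E} in $B_{2R}(x)$, then $u(x)\big(\inf_{B_R(x)}u\big)^{p-1}\le C(n,p)R^{p-n}$.
\end{thm}
\noindent The proof uses two lemmas. The first says that fast decay, once reached, persists.

\begin{lm}\label{tail}
Let $u_k$ solve \eqref{E} in $B_{R_k}$, $R_k\le\infty$, with $u_k\le C$ and $u_k(0)\ge c>0$. Set $N_k(r)=r^\gamma\inf_{B_r}u_k$. Let $r_k\le r_k'<\infty$ satisfy $r_k\to\infty$ and $r_k'/R_k\to0$. If $N_k(r_k)\le\Lambda$, then $N_k(r_k')\le\Lambda+1$ for $k$ large.
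\end{lm}
\begin{proof}
If not, passing to a subsequence and decreasing $r_k'$, we may assume that $N_k\le N_k(r'_k)=\Lambda+1$ on $[r_k,r_k']$. By \eqref{har}, $\int_{B_1}u_k^q\ge c$, and then $N_k\ge c$ on $[r_k,r_k']$ by \eqref{sup}.

Take any $s_k\in[r_k,r_k']$ and consider $s_k^au_k(s_kx)$. Its infimum $m_k$ on $B_1$ is comparable to $s_k^{a-\gamma}$, so $m_k^{1-p}$ is comparable to $s_k^a$ and Proposition \ref{comp} applies. The measure $-\Delta_pW_k$ gives the ball $B_{1/s_k}$ the mass $m_k^{1-p}s_k^{-a}\int_{B_1}u_k^q\ge c$. Hence $W$ has a pole at $0$, and since $\Po(u_k)=0$ we get $W=|x|^{-\gamma}$. As $s_k$ was arbitrary, we have, uniformly for $r\in[r_k,r_k']$,
$$\max_{\partial B_r}u_k\le Cr^{-\gamma},\qquad \int_{B_r}u_k^q=\big(n\omega_n\gamma^{p-1}+o(1)\big)N_k(r)^{p-1}.$$
Since $\gamma q>n$, the first estimate gives $\int_{B_{r_k'}\setminus B_{r_k}}u_k^q\to0$. The second then gives $N_k(r_k')-N_k(r_k)\to0$, a contradiction.
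\end{proof}

\begin{lm}\label{ent}
If $u$ is a bounded solution of \eqref{E} in $\R^n$, then $r^\gamma\inf_{B_r}u$ is bounded.
\end{lm}
\begin{proof}
By scaling, assume $u\le1$. As in \cite{Ou,SeZo}, set $v=u^{-1/a}$ and $X=|\nabla v|^{p-2}\nabla v$, so that
$$\dv X=P:=\frac1v\Big(\frac n{p'}|\nabla v|^p+a^{1-p}\Big).$$
Given $x$, define $\ell=\ell(x)\ge1$ by $\sup_{B_\ell(x)}u=\ell^{-a}$, and let $h(x)=\sup_{B_{2\ell}(x)}u\le1$. Lemma \ref{core} and \eqref{sup} give $\ell^{n-p}u(x)^{p-1}\ge c/h(x)$, while \eqref{har} gives $|\nabla u(x)|\le Cu(x)/\ell$. Therefore
\begin{equation}\label{Pb}
\frac{|\nabla v|^p}{v}(x)\le C\big(\ell^{n-p}u(x)^{p-1}\big)^{-1/a}\le Ch(x)^{1/a}.
\end{equation}
In particular, $P_0=\sup P$ is finite.

\medskip\noindent We claim that there are points $x_k$ with $P(x_k)\to P_0$ and $u(x_k)\to0$. Otherwise, suitable translates of $u$ converge in $C^1_{\rm loc}$ to a positive entire solution for which $P$ attains its maximum $P_0$. It suffices to show that $P\equiv P_0$ for this limit: its infimum is $0$ by \eqref{mr}, so a diagonal argument then provides the points $x_k$. We keep the notation $u,v,P$ for the limit, and show that $P=P_0$ near any point $x_0$ with $P(x_0)=P_0$.

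If $\nabla v(x_0)\ne0$, let $\mathbf A$ be the derivative of $\xi\mapsto|\xi|^{p-2}\xi$ at $\nabla v$. Then $DX=\mathbf AD^2v$ has real eigenvalues, and $v\mathbf A\nabla P=(p-1)(n\,DX\,X-PX)$. Consequently
$$\dv(v\mathbf A\nabla P)-(p-1)(n-1)\langle X,\nabla P\rangle=(p-1)\big(n\operatorname{tr}(DX^2)-P^2\big)\ge0$$
near $x_0$, and the strong maximum principle applies.

If $\nabla v(x_0)=0$, set $v_0=v(x_0)$. The inequality $P\le P_0$ reads $\frac n{p'}|\nabla v|^p\le P_0(v-v_0)$. Equality holds for $V=U^{-1/a}$, where $U$ is the bubble centered at $x_0$ with $U(x_0)=u(x_0)$. Integrating along rays gives $v_0\le v\le V$, so $u\ge U$. Moreover, $|\nabla u|^{p-1}\le C_0[v^{-n}(v-v_0)]^{1/p'}$ with a constant for which $U$ gives equality, and the right-hand side increases with $v$ near $v_0$. Thus, for small $r$,
$$\int_{B_r(x_0)}u^q\le\int_{\partial B_r(x_0)}|\nabla u|^{p-1}\le\int_{\partial B_r(x_0)}|\nabla U|^{p-1}=\int_{B_r(x_0)}U^q.$$
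So $u=U$ and $P=P_0$ near $x_0$. The claim follows.

\medskip\noindent At the points $x_k$, the left-hand side of \eqref{Pb} is bounded away from $0$. Hence $h(x_k)\ge c$ and $u(x_k)$ is comparable to $\ell(x_k)^{-\gamma}$, so that $r_k:=2\ell(x_k)\to\infty$. Choose $z_k\in B_{r_k}(x_k)$ with $u(z_k)\ge c/2$. Then $r_k^\gamma\inf_{B_{r_k}(z_k)}u\le\Lambda$ for some $\Lambda$. By Lemma \ref{tail}, for large $k$ we have $r^\gamma\inf_{B_r(z_k)}u\le\Lambda+1$ for all $r\ge r_k$. Fixing one such $k$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schoen}]
We may take $x=0$ and $R=1$. Suppose that $u_k(0)(\inf_{B_1}u_k)^{p-1}\to\infty$. Let $z_k$ maximize $u_k(x)(1-|x|)^{n-p}$ on $\overline{B_1}$, and set
$$h_k=u_k(z_k),\qquad R_k=\tfrac12(1-|z_k|)h_k^{1/a},\qquad \hat u_k(x)=h_k^{-1}u_k(z_k+h_k^{-1/a}x).$$
Then $\hat u_k(0)=1$ and $\hat u_k\le2^{n-p}$ in $B_{R_k}$. With $N_k(r)=r^\gamma\inf_{B_r}\hat u_k$ we have
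$$N_k(R_k)^{p-1}\ge2^{p-n}h_k(1-|z_k|)^{n-p}\big(\inf_{B_1}u_k\big)^{p-1}\to\infty.$$
Hence $R_k\to\infty$, and $N_k(r_k')\to\infty$ if $r_k'/R_k\to0$ slowly enough. On the other hand, a subsequence of $\hat u_k$ converges to a bounded entire solution. By Lemma \ref{ent}, $N_k(r_k)$ is bounded if $r_k\to\infty$ slowly enough. This contradicts Lemma \ref{tail}.
\end{proof}

\section{An isoperimetric argument}
\noindent For $K>1$, let $\mathcal S$ be the set of solutions in $\R^n\setminus\{0\}$ such that
$$K^{-1}\le|x|^au(x)\le K.$$
This class is scale invariant. By \eqref{har} it is compact in $C^1_{\rm loc}(\R^n\setminus\{0\})$, and $|\nabla u|\le C|x|^{-n/p}$ on it. This section proves:
\begin{thm}\label{iso}
Every $u\in\mathcal S$ is radial, and hence is a Fowler solution.
\end{thm}

\noindent For $t>0$, the set $\Omega_t=\{u>t\}\cup\{0\}$ is open and lies between two balls of radius comparable to $t^{-1/a}$. Its torsion function $\psi_t\in H^1_0(\Omega_t)$ solves $-\Delta\psi_t=n$, and we extend it by zero.

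\begin{oss}\label{rem}
In the scheme of \cite{Esp}, the deficit in the H\"older and isoperimetric inequalities on $\partial\Omega_t$ would be multiplied by $nt^q|\Omega_t|-a\int_{\Omega_t}u^q$. On a Fowler solution this weight is $n\omega_nr^a\dot\zeta$, which changes sign or vanishes identically. The formula below has no such weight.
\end{oss}

\noindent We first work with smooth functions. For $\epsilon>0$ let
$$\Phi(s)=\tfrac1p\big[(\epsilon+s^2)^{p/2}-\epsilon^{p/2}\big],\qquad \Psi(s)=s\Phi'(s)-\Phi(s),\qquad \mathcal Aw=-\dv\big((\epsilon+|\nabla w|^2)^{\frac{p-2}2}\nabla w\big).$$
Let $w$ be a smooth Morse function near the closure of an annulus $D=B_R\setminus\overline{B_{1/R}}$. Let $I$ be a compact interval with $w>\max I$ on $\partial B_{1/R}$ and $w<\min I$ on $\partial B_R$. For $t\in I$ set $\Omega_t=\{x\in D:w>t\}\cup\overline{B_{1/R}}$, with torsion function $\psi=\psi_t$. At a regular value $t$, let $\nu$ be the outer normal to $\partial\Omega_t$, and set
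$$g=|\nabla w|,\qquad \beta=|\nabla\psi|\big|_{\partial\Omega_t},\qquad \mathcal D(t)=\int_{\partial\Omega_t}\Psi(g)\big(\beta-\langle x,\nu\rangle\big).$$
The divergence theorem gives
\begin{equation}\label{zero}
\int_{\partial\Omega_t}\beta=\int_{\partial\Omega_t}\langle x,\nu\rangle=n|\Omega_t|.
\end{equation}
In this section a dot stands for $-\partial_t$.

\begin{lm}\label{formula}
The function $\mathcal D$ extends continuously to $I$. At each regular value, $\dot\psi>0$ in $\overline{\Omega_t}$ and, with $S=(|\nabla\psi|^2+2\psi)^{1/2}$,
\begin{equation}\label{key}
\dot{\mathcal D}\ \ge\ \int_{\partial\Omega_t}\big(\beta-\langle x,\nu\rangle\big)\mathcal Aw+\frac1n\int_{\Omega_t}\Phi'\Big(\frac S{\dot\psi}\Big)\frac{|D^2\psi+{\rm Id}|^2}{S}.
\end{equation}
\end{lm}
\begin{proof}
As $t$ decreases, $\partial\Omega_t$ moves with normal velocity $1/g$. So $\dot\psi$ is harmonic in $\Omega_t$ with boundary values $\beta/g$, which are positive by the Hopf lemma. With $\nu=-\nabla w/g$ and $\kappa=\dv\nu$, on $\partial\Omega_t$ we have
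$$\psi_{\nu\nu}=\kappa\beta-n,\qquad \mathcal Aw=\Phi''(g)\partial_\nu g+\kappa\Phi'(g).$$
Along the normal flow, the derivatives of $\Psi(g)$, of $\beta$ and of the area element are, respectively,
$$\Phi''(g)\partial_\nu g,\qquad -\partial_\nu\dot\psi+\frac{n-\kappa\beta}g,\qquad \frac\kappa g\,d\sigma.$$
Hence $\Theta(t)=\int_{\partial\Omega_t}\Psi(g)\beta$ satisfies
\begin{equation}\label{d1}
\dot\Theta=\int_{\partial\Omega_t}\Big[\beta\mathcal Aw-\kappa\beta\Phi'(g)-\Psi(g)\partial_\nu\dot\psi+\frac{n\Psi(g)}g\Big].
\end{equation}
The Pohozaev field $Y=\langle x,\nabla w\rangle\Phi'(g)\nabla w/g-\Phi(g)x$ is smooth and satisfies
$$\dv Y=-\langle x,\nabla w\rangle\mathcal Aw+g\Phi'(g)-n\Phi(g),\qquad \langle Y,\nu\rangle=\Psi(g)\langle x,\nu\rangle.$$
So $\Theta_0(t)=\int_{\partial\Omega_t}\Psi(g)\langle x,\nu\rangle$ extends continuously to $I$, and by the co-area formula
\begin{equation}\label{d2}
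\dot\Theta_0=\int_{\partial\Omega_t}\Big[\langle x,\nu\rangle\mathcal Aw+\Phi'(g)-\frac{n\Phi(g)}g\Big].
\end{equation}

Now consider $G=\dot\psi\,\Phi(S/\dot\psi)$ in $\overline{\Omega_t}$. On the boundary, $S=\beta$, $S/\dot\psi=g$ and $\partial_\nu S=-\psi_{\nu\nu}-1=n-1-\kappa\beta$. Thus
$$\partial_\nu G=(n-1-\kappa\beta)\Phi'(g)-\Psi(g)\partial_\nu\dot\psi.$$
Subtracting \eqref{d2} from \eqref{d1}, we obtain
$$\dot{\mathcal D}=\int_{\partial\Omega_t}\big(\beta-\langle x,\nu\rangle\big)\mathcal Aw+\int_{\Omega_t}\Delta G.$$
Since $\dot\psi$ is harmonic and $\Phi$ is convex,
$$\Delta G=\Phi'(S/\dot\psi)\Delta S+\Phi''(S/\dot\psi)\,\dot\psi\,|\nabla(S/\dot\psi)|^2\ge\Phi'(S/\dot\psi)\Delta S.$$
The matrix $E=D^2\psi+{\rm Id}$ is trace-free, and $\nabla S^2=2E\nabla\psi$, $\Delta S^2=2|E|^2$. Using $|E\xi|^2\le\frac{n-1}n|E|^2|\xi|^2$ and $|\nabla\psi|\le S$, we get
$$\Delta S=\frac{|E|^2}S-\frac{|E\nabla\psi|^2}{S^3}\ge\frac{|E|^2}{nS}.$$
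This proves \eqref{key}.

\medskip\noindent It remains to check that $\Theta$ is continuous at the finitely many critical values. Take $\eta\in C^\infty(\R^n)$ equal to $\Psi(g)$ on $\{w\in I\}$. By Green's formula,
$$\Theta(t)=n\int_{\Omega_t}\eta+\int\psi_t\Delta\eta,$$
so it is enough that $t\mapsto\psi_t$ be continuous in $L^1$. As $s\downarrow t$, the sets $\Omega_s$ increase to $\Omega_t$, and $\psi_s\to\psi_t$. As $s\uparrow t$, the functions $\psi_s$ decrease to a bounded $\psi^*\in H^1(\R^n)$, which solves $-\Delta\psi^*=n$ in $\Omega_t$ and vanishes a.e. outside $\Omega_t$. The boundary of $\Omega_t$ is smooth except at finitely many points, which have zero capacity. Hence $\psi^*\in H^1_0(\Omega_t)$ and $\psi^*=\psi_t$.
\end{proof}

\noindent We return to $u\in\mathcal S$. Let $\rho=\frac14(2K)^{-1/a}$, so that $u>2$ in $\overline{B_{2\rho}}$, and define
$$\mathcal E(u)=\int_1^2\!\!\int_{B_\rho}|D^2\psi_t+{\rm Id}|^2\,dx\,dt,\qquad \mathcal O(u)=\osc_{\{u=1\}}|\nabla u|,\qquad u^{(j)}(x)=2^{-j}u(2^{-j/a}x).$$
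Each $u^{(j)}$, $j\in\mathbb Z$, belongs to $\mathcal S$. The quantity $\mathcal O$ is bounded and upper semicontinuous on $\mathcal S$, and it vanishes on Fowler solutions.

The quantity $\mathcal E$ is continuous on $\mathcal S$. Indeed, if $u_k\to u$, then the torsion functions $\psi_t^k$ of $u_k$ satisfy $\psi_{t+\eta}\le\psi_t^k\le\psi_{t-\eta}$ for any small $\eta>0$ and large $k$. The monotone map $t\mapsto\psi_t\in L^1$ has at most countably many jumps, so $\psi_t^k\to\psi_t$ in $L^1$ for a.e. $t$. The differences are harmonic and uniformly bounded in $B_{2\rho}$, and dominated convergence applies.

\begin{pro}\label{sum}
There is $C=C(n,p,K)$ such that, for all $u\in\mathcal S$ and all integers $i<l$,
\begin{equation}\label{sumeq}
\sum_{j=i}^{l-1}\mathcal E(u^{(j)})^{p+1}\le C\big[\mathcal O(u^{(i)})+\mathcal O(u^{(l)})\big].
\end{equation}
\end{pro}
\begin{proof}
Let $I=[2^{i-1},2^{l+1}]$ and fix $R$ large. On an annulus containing $\overline D$, solve $\mathcal Aw=f_\epsilon$ with boundary data $u$, where $f_\epsilon$ is smooth and tends uniformly to $u^q$ as $\epsilon\to0$. The solution $w=w_\epsilon$ is smooth in the interior, and the uniform $C^{1,\alpha}$ estimates of \cite{Dib,Tol} give $w\to u$ in $C^1(\overline D)$. Adding a sufficiently small linear function, we may also assume that $w$ is a Morse function. Then $\mathcal Aw=w^q+e$, with $e\to0$ uniformly in $D$.

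By \eqref{zero}, the term $w^q$, which is constant on $\partial\Omega_t$, does not contribute to the first integral in \eqref{key}. By \eqref{zero} and the co-area formula, the contribution of $e$ tends to $0$ in $L^1(I)$. We claim that, as $\epsilon\to0$,
\begin{equation}\label{two}
\mathcal E(u^{(j)})^{p+1}\le C\big[\mathcal D(2^j)-\mathcal D(2^{j+1})+o(1)\big],\qquad |\mathcal D(2^j)|\le C\mathcal O(u^{(j)})+o(1),
\end{equation}
for $i\le j\le l$. Summing the first inequality over $j<l$ and using the second then gives \eqref{sumeq}. The quantity $\mathcal D$ is scale invariant, up to multiplying $\epsilon$ by a constant, so it suffices to prove \eqref{two} for $j=0$.

\medskip\noindent For the torsion functions of $w$, on $B_\rho\times[1,2]$ we have $c\le S\le C$ and $|E|\le C$, where $E=D^2\psi+{\rm Id}$. Also, $\int_1^2\dot\psi\,dt\le\psi_1\le C$. For $\epsilon\le1$ we have $\Phi'(s)\ge c\min\{s,1\}^p$, and therefore $\Phi'(S/\dot\psi)\ge c(1+\dot\psi)^{-p}$. By H\"older's inequality and Lemma \ref{formula},
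\begin{align*}
\Big(\int_1^2\!\!\int_{B_\rho}|E|^2\Big)^{p+1}&\le C\Big(\int_1^2\!\!\int_{B_\rho}|E|^{\frac2{p+1}}\Big)^{p+1}\le C\Big(\int_1^2\!\!\int_{B_\rho}(1+\dot\psi)\Big)^p\int_1^2\!\!\int_{B_\rho}\frac{|E|^2}{(1+\dot\psi)^p}\\
&\le C\big[\mathcal D(1)-\mathcal D(2)+o(1)\big].
\end{align*}
The left-hand side tends to $\mathcal E(u)^{p+1}$, by the argument used for the continuity of $\mathcal E$. This is the first inequality in \eqref{two}.

\medskip\noindent Next, let $t$ be a regular value near $1$, and let $g_-$, $g_+$ be the minimum and maximum of $g$ on $\partial\Omega_t$. Since $\Psi'(s)=s\Phi''(s)\le p\Phi'(s)$, we have $0\le\Psi(g)-\Psi(g_-)\le p(g_+-g_-)\Phi'(g)$ there. By \eqref{zero},
$$|\mathcal D(t)|\le p(g_+-g_-)\int_{\partial\Omega_t}\Phi'(g)(\beta+|x|)\le C(g_+-g_-)\Big(1+\int_{\partial\Omega_t}\Phi'(g)\Big).$$
As $\mathcal Aw>0$, the last integral is at most the flux through a fixed sphere enclosing $\Omega_t$, and so it is bounded. Letting $t\to1$ and using $w\to u$ in $C^1$ gives the second inequality in \eqref{two}.
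\end{proof}

\noindent The equality case is as follows.
\begin{lm}\label{rigid}
If $u\in\mathcal S$ and $\mathcal E(u^{(j)})=0$ for all $j\in\mathbb Z$, then $u$ is radial.
\end{lm}
\begin{proof}
Let $\Omega_t^0$ be the component of $\Omega_t$ containing $0$. For a.e. $t>0$ we have $D^2\psi_t=-{\rm Id}$ near $0$. By analyticity, $\psi_t=Q:=\frac12(R^2-|x-x_0|^2)$ in $\Omega_t^0$ for some $R$ and $x_0$. As $\psi_t>0$, it follows that $\Omega_t^0\subset B:=B_R(x_0)$.

Since $Q\chi_{\Omega_t^0}\in H^1(\R^n)$, the characteristic function $\chi_{\Omega_t^0}$ belongs to $H^1_{\rm loc}(B)$, and so it equals $1$ a.e. in $B$. Thus $u\ge t$ in $B$. The strong minimum principle gives $u>t$ in $B$, that is, $\Omega_t^0=B$. Because $\Omega_t^0=\bigcup_{s>t}\Omega_s^0$, we conclude that $\Omega_t^0=B_{R(t)}(x(t))$ is a ball for every $t>0$.

\medskip\noindent On the closed ball $\bigcap_{s<t}\overline{\Omega_s^0}$ we have $u\ge t$, so the strong minimum principle shows that this ball is $\overline{\Omega_t^0}$. Hence every $x\ne0$ lies on $\partial\Omega_t^0$ for $t=\sup\{s:x\in\Omega_s^0\}$. All level sets of $u$ are therefore spheres. By the Hopf lemma \cite{Vaz}, $\nabla u\ne0$ on them, so that $u$, $x(t)$ and $R(t)$ are smooth. Differentiating $u(x(t)+R(t)\nu)=t$, we find
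\begin{equation}\label{grad}
|\nabla u|^{-1}=-R'(t)-\langle x'(t),\nu\rangle\qquad\hbox{on }\partial\Omega_t.
\end{equation}

The tensor $|\nabla u|^{p-2}\nabla u\otimes\nabla u+\big(\frac{u^{q+1}}{q+1}-\frac{|\nabla u|^p}p\big){\rm Id}$ is divergence free, so $F=\int_{\partial\Omega_t}|\nabla u|^p\nu$ does not depend on $t$. Since $|F|\le Ct^{1/a}$, letting $t\to0$ gives $F=0$. But by \eqref{grad}, pairing $\nu$ with $-\nu$, we have $\langle F,x'(t)\rangle>0$ unless $x'(t)=0$. So the spheres are concentric, and they shrink to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
As $\mathcal O$ is bounded on $\mathcal S$, \eqref{sumeq} shows that $\mathcal E(u^{(j)})\to0$ as $|j|\to\infty$. If $v$ is a limit point of $u^{(j)}$ as $|j|\to\infty$, the continuity of $\mathcal E$ gives $\mathcal E(v^{(j)})=0$ for all $j$. By Lemma \ref{rigid}, $v$ is a Fowler solution. Hence $\mathcal O(u^{(j)})\to0$ as $|j|\to\infty$. Letting $i\to-\infty$ and $l\to+\infty$ in \eqref{sumeq}, we get $\mathcal E(u^{(j)})=0$ for all $j$, and Lemma \ref{rigid} applies to $u$ itself.
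\end{proof}

\section{The Pohozaev invariant}
\noindent We now show that Theorem \ref{iso} covers all non-removable singularities. Let $u$ solve \eqref{E} in $B_1\setminus\{0\}$, and set $\theta(r)=r^am(r)$. By \eqref{mr} and Theorem \ref{schoen}, applied in $B_{|x|}(x)$,
\begin{equation}\label{vis}
\theta(|x|)\le C,\qquad \theta(|x|)\le|x|^au(x)\le C\theta(|x|)^{1-p}
\end{equation}
for $0<|x|<1/4$, and for all $x\ne0$ if $u$ is a solution in $\R^n\setminus\{0\}$. By \eqref{mr}, the values of $\theta$ at comparable radii are comparable. So Proposition \ref{comp} applies to $u_{r_k}$ whenever $\theta(r_k)\to0$ and either $r_k\to0$ or, for a global solution, $r_k\to\infty$. In particular,
\begin{equation}\label{Pzero}
\hbox{if such a sequence $r_k$ exists, then }\Po(u)=0.
\end{equation}

\begin{thm}\label{bounds}
Let $u$ solve \eqref{E} in $B_1\setminus\{0\}$. Then either the singularity is removable, or $c\le|x|^au(x)\le C$ near $0$ for some $c,C>0$.
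\end{thm}
\begin{proof}
If $\liminf_{r\to0}\theta(r)>0$, the bounds follow from \eqref{vis}. Assume that $\liminf_{r\to0}\theta(r)=0$, so that $\Po(u)=0$ by \eqref{Pzero}. By Proposition \ref{comp}, whenever $r_k\to0$ and $\theta(r_k)\to0$, a subsequence of $\theta(r_k\varrho)/\theta(r_k)$ converges to one of the functions
\begin{equation}\label{prof}
\varrho^a,\qquad \varrho^a\Big(\frac{1+d}{\varrho+d}\Big)^\gamma\quad(d\ge0).
\end{equation}
The first occurs only when $W\equiv1$. The logarithm of each function in \eqref{prof} is either strictly concave in $\log\varrho$, or linear with nonzero slope. Arguing by contradiction, we find $\epsilon_0>0$ such that
\begin{equation}\label{neck}
r<\epsilon_0,\quad \theta(r)<\epsilon_0\qquad\Longrightarrow\qquad\min\{\theta(2r),\theta(r/2)\}<\theta(r).
\end{equation}

Let $\theta_j=\theta(2^{-j})$ and fix $j_0$ with $2^{-j_0}<\epsilon_0$. Let $j>j_0$ be the first index with $\theta_j<\min\{\epsilon_0,\theta_{j_0}\}$. Then $\theta_j<\theta_{j-1}$, so \eqref{neck} gives $\theta_{j+1}<\theta_j$. By induction, $\theta_j$ eventually decreases to $0$.

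Along dyadic radii $r_k$, every limit in \eqref{prof} is therefore at least $1$ at $\varrho=2,4,8,\dots$ Since $\gamma>a$, only $\varrho^a$ is possible. Hence $u(2^{-j}x)/m(2^{-j})\to1$ locally uniformly in $\R^n\setminus\{0\}$, and so $u=O(|x|^{-\epsilon})$ for every $\epsilon>0$.

Thus $-\Delta_pu=Vu^{p-1}$, where $V=u^{p/a}$ is in $L^s$ near $0$ for every $s<\infty$. By Serrin's theorem \cite{Ser2}, a positive solution of such an equation either has a removable singularity or is comparable to $|x|^{-\gamma}$. The second alternative has just been excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose first that the singularity is not removable. By Theorems \ref{bounds} and \ref{iso}, a sequence $u_{r_k}$ with $r_k\to0$ converges in $C^1_{\rm loc}(\R^n\setminus\{0\})$ to a Fowler solution. Hence $\Po(u)<0$, and \eqref{Pzero} gives $\liminf_{r\to\infty}\theta(r)>0$. By \eqref{vis}, $u\in\mathcal S$ for some $K$, and Theorem \ref{iso} shows that $u$ is a Fowler solution.

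If the singularity is removable, then $u$ is entire. Theorem \ref{schoen} and \eqref{sup}, with $R\to\infty$, give $u(x)\int_{\R^n}u^q\le C$ for all $x$. So $u\in L^{q+1}(\R^n)$, and $\nabla u\in L^p(\R^n)$ by the Caccioppoli inequality. Positive finite energy solutions are bubbles by \cite{DMMS,Sci,Vet}.
\end{proof}

\section{Behavior of $u$ at the origin}
\noindent We finally prove Theorem \ref{thm2}. Assume that the singularity is not removable, and fix $\delta\in(0,1)$. By Theorems \ref{bounds} and \ref{iso}, the family $u_r$ is precompact in $C^1_{\rm loc}(\R^n\setminus\{0\})$ as $r\to0$, and its limit points are Fowler solutions with Pohozaev invariant $\Po(u)$. Their gradients do not vanish. So $u$ is smooth in some $\overline{B_{r_0}}\setminus\{0\}$, and the compactness holds in $C^\infty_{\rm loc}$.

\begin{lm}\label{rot}
For all $i,j$, the function $\phi=x_i\partial_ju-x_j\partial_iu$ satisfies $\phi=O(|x|^{\delta-a})$ as $x\to0$.
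\end{lm}
\begin{proof}
The function $\phi$ solves the linearization of \eqref{E} at $u$ and has zero mean on spheres. Moreover, $\eta(r)=r^a\max_{\partial B_r}|\phi|\to0$ as $r\to0$. Suppose that $\eta(r)r^{-\delta}$ is unbounded. Let $r_k$ maximize $\eta(r)/\max\{r,1/k\}^\delta$ on $(0,r_0]$. The maxima tend to infinity, so $r_k\to0$. The functions $\phi_k(x)=r_k^a\phi(r_kx)/\eta(r_k)$ satisfy
$$\max_{\partial B_1}|\phi_k|=1,\qquad |x|^a|\phi_k(x)|\le\max\{1,|x|^\delta\}\quad\hbox{for }|x|\le r_0/r_k.$$
Along a subsequence they converge to a nontrivial solution of the linearization at a Fowler solution $U$, with the same bound and with zero spherical means.

Some spherical harmonic component of the limit, with eigenvalue $\lambda\ge n-1$, has a nonzero coefficient $f(r)$. It solves
$$-(p-1)r^{1-n}\big(r^{n-1}|U'|^{p-2}f'\big)'+\lambda r^{-2}|U'|^{p-2}f=qU^{q-1}f.$$
By translation invariance, $U'$ solves this equation with $\lambda=n-1$. Writing $f=hU'$ and $\varpi=r^{n-1}|U'|^p$, which is comparable to $1/r$, we get
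$$(p-1)(\varpi h')'=(\lambda-n+1)r^{-2}\varpi h,\qquad |h|\le Cr\max\{1,r^\delta\}.$$
Since $h(0^+)=0$ and $h\not\equiv0$, after a change of sign there is $r_1$ with $h(r_1)>0$ and $h'(r_1)>0$. Then $\varpi h'$ is nondecreasing for $r\ge r_1$. Hence $h\ge cr^2$ for large $r$, which is impossible as $\delta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\bar u(r)$ be the spherical mean of $u$. By Lemma \ref{rot} and Schauder estimates,
\begin{equation}\label{mean}
D^k(u-\bar u)=O(|x|^{\delta-a-k}),\qquad k=0,1,2.
\end{equation}
Expand the equation and $\Po(u)$ around $\bar u$, and average over spheres. The terms which are linear in $u-\bar u$ drop out. So the pair $y=r^a\bar u$, $\zeta=(-r^{a+1}\bar u')^{p-1}$ satisfies, as $s=\log r\to-\infty$,
$$\dot y=-\mathcal H_\zeta,\qquad \dot\zeta=\mathcal H_y+O(e^{2\delta s}),\qquad \mathcal H(y,\zeta)=h_0+O(e^{2\delta s}),\qquad h_0=\frac{\Po(u)}{n\omega_n}.$$
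Moreover, $(y,\zeta)$ approaches the unique orbit of \eqref{ham} at level $h_0$.

If this orbit is the nondegenerate minimum of $\mathcal H$, then $y=a^a+O(e^{\delta s})$. Otherwise, near the orbit there are coordinates $(\mathcal H,\vartheta)$ in which \eqref{ham} reads $\dot{\mathcal H}=0$, $\dot\vartheta=\tau(\mathcal H)$, with $\tau$ smooth. For our pair, $\dot\vartheta=\tau(h_0)+O(e^{2\delta s})$, and so $\vartheta=\tau(h_0)s+\vartheta_0+O(e^{2\delta s})$ for some $\vartheta_0$.

In both cases $\bar u=u_F(1+O(r^\delta))$ for a Fowler solution $u_F$. Distinct Fowler solutions are not asymptotic to each other, so $u_F$ does not depend on $\delta$. Together with \eqref{mean}, this proves the theorem.
\end{proof}

\end{document}
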